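# Every non-real number field is the invariant trace field of a closed hyperbolic 3-manifold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The invariant trace field of a finite-volume hyperbolic 3-manifold is a non-real number field in $\mathbb C$. Neumann and Tsvietkova [NT] show how to read this field from the geometry of a cusped manifold. The inverse problem, raised by Neumann and Reid around 1990, asks which fields occur.

Neumann conjectured that every non-real number field $K\subset\mathbb C$ occurs, with any prescribed invariant quaternion algebra [N, Conjecture 1]. He also asked whether Bloch invariants of manifolds generate the Bloch group $\mathcal B(K)$, or at least $\mathcal B(K)\otimes\mathbb Q$.

Previously, arithmetic manifolds realized the fields with exactly one complex place, and Neumann and Reid realized the non-real multiquadratic fields (see [MR, N]). Further evidence came from special families and from computation [NY, GH]. Jeon [J] studied the analogue for surfaces.

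We solve the problem for fields.

**Theorem A.** *Let $K\subset\mathbb C$ be a non-real number field and $A$ a quaternion division algebra over $K$. There is a closed orientable hyperbolic 3-manifold with invariant trace field $K$, invariant quaternion algebra $A$, and integral traces. There are infinitely many commensurability classes of such manifolds, unless $K$ has one complex place and $A$ ramifies at every real place.*

Every number field has infinitely many quaternion division algebras. So every non-real number field is the invariant trace field of infinitely many incommensurable closed manifolds. This also answers a question of Chesebro and DeBlois [CD].

**Theorem B.** *The Bloch invariants of the manifolds in Theorem A span $\mathcal B(K)\otimes\mathbb Q$.*

The one case of Neumann's conjecture not treated here is $A=M_2(K)$. In particular, we do not construct cusped manifolds.

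**Setting.** Let $\Gamma$ be a torsion-free finite-index subgroup of the norm-one group of an order in $A$. Let $X$ be the product of the spaces $\mathbb H^3$ and $\mathbb H^2$ belonging to the split archimedean places other than the given one. Then $\Gamma$ acts freely and cocompactly on $\mathbb X=\mathbb H^3\times X$. Put $Y=\Gamma\backslash\mathbb X$ and $d=\dim X$. Write $\ell$ and $\ell_X$ for translation length in the two factors.

**Theorem C.** *For every $\eta>0$, the group $\Gamma$ contains a subgroup $\Lambda$ which acts on $\mathbb H^3$ as a cocompact lattice and satisfies $\ell_X\le\eta\,\ell$. The fundamental classes of these subgroups span $H_3(\Gamma;\mathbb Q)$.*

This is trivial for $d=0$, so we assume $d>0$.

**Method.** Neumann [N] proposed looking for 3-manifolds inside $Y$. We first construct an equidistributed, almost totally geodesic surface $F$ in $Y$ (§3). Its lifts bound many truncated polyhedra. We weight these so that their faces match exactly (§§4–6). A combinatorial result (§2) glues them with total angle exactly $2\pi$ around each edge. Finally, we close up the resulting manifold along its boundary, which covers $F$ (§7).

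Assembling equidistributed pieces follows Kahn and Markovic [KM]. Matching boundaries in finite covers follows Agol [A] and Wise [W]. The fans in §4 are inspired by Brooks [B]. A comparison of discrete and topologized complexes like that in §5 appears in [GR].

## 2. Two gluing statements

**Lemma 1.** *Let $P$ be a compact complex whose components have hyperbolic, virtually compact special fundamental groups. Let $\Sigma\to P$ be a map of a compact complex. Suppose that the components of $\Sigma$ are $\pi_1$-injective and give a malnormal family of quasiconvex subgroups in each component of $P$. Let $\Sigma\to\Sigma_0$ be a finite covering.*

*Choose any sufficiently deep finite regular covers of the components of $\Sigma_0$. Then $P$ has a finite cover of constant degree in which every component of the induced cover of $\Sigma$ is one of the chosen covers.*

Here "sufficiently deep" means that the corresponding subgroups lie in certain fixed finite-index subgroups.

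*Proof.* Let $\{H_j\}$ be such a family in a group $G$. Wise's malnormal special quotient theorem [W, AGM] gives finite-index subgroups $\dot H_j\le H_j$ with the following property. For all finite-index normal $H_j'\triangleleft H_j$ contained in $\dot H_j$, the quotient $G/\langle\!\langle H_j'\rangle\!\rangle$ is hyperbolic and virtually special, and each $H_j/H_j'$ embeds in it. This quotient is residually finite, so the groups $H_j/H_j'$ embed in a finite quotient. Take the corresponding covers, and equalize degrees by taking disjoint copies. ∎

A *system* is a collection of *cells*, *facets* and *ridges* on which $\Gamma$ acts freely with finitely many orbits, subject to the following conditions.

- Either all cells are polygons, with sides as facets and vertices as ridges, or all are 3-balls with simplicial boundary, with triangles as facets and edges as ridges.
- Each facet has two sides, and a cell containing it lies on one side.
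- Each ridge lies in finitely many cells. A facet $x$ at that ridge has an angle $\theta(x)\in\mathbb R/2\pi\mathbb Z$, a forward side and a backward side.
- A cell at a ridge runs from the forward side of one facet to the backward side of another. It increases the angle by a positive amount, called its *step*.

A *ring* is a closed cycle of consecutive cells at a ridge whose steps total $2\pi$.

Invariant weights $w(c)>0$ on cells are *balanced* if the two sides of each facet $Q$ carry the same total weight $m(Q)$. Each ridge then has a Markov chain: from $x$, cross the forward cell $c$ with probability $w(c)/m(x)$. Lift this chain so that angles are real. The total weight $f$ of cells crossing a given angle is independent of that angle.

Call the ridge *$(C,h)$-mixing* if all steps are at most $h$ and the following holds. For each $x$ there is a closed interval of length $4h$ in $[\theta(x),\theta(x)+Ch]$ such that every $y$ with angle in this interval satisfies
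$$\Pr(\text{the chain from }x\text{ visits }y\text{ within }C\text{ steps})\ge \frac{m(y)}{Cf}.$$

**Proposition 2.** *There is a function $h_0(C)>0$ with the following property. Let $w$ be rational balanced weights. Suppose that cells with at most four facets carry at least half the weight on each side of each facet. Suppose that each ridge $e$ is $(C_e,h_e)$-mixing with $h_e\le h_0(C_e)$.*

*Then finitely many copies of the cells, in numbers proportional to $w$, can be glued along all their facets by elements of $\Gamma$ so that the cycle around every ridge is a ring.*

*Proof.* We work with orbits and clear denominators whenever needed. Facets and ridges of a cell are distinguished by their positions in it.

**Step 1: marks.** Call a cell *small* if it has at most four facets, and put $p=1/120$. On each side of each facet $Q$, form compound cells of total weight $p\,m(Q)$ as follows. Choose a small cell on that side, and attach a small cell across each of its other facets. All choices are proportional to $w$. Declare the facet $Q$ of the compound cell *marked*.

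This uses at most a fraction $8p+48p<1/2$ of the weight of any cell. Keep the unused weight as it is. The new system, whose weights we again call $w$, is balanced separately on marked and unmarked facets.

At each ridge, $f$ is unchanged. Every old transition survives with at least half its old probability. Consecutive unmarked facets are at most $4h$ apart. From an unmarked facet, the next facet is marked with probability at least $p/4$.

Partition the ridges of each cell into *classes*. The ridges of its marked facet, if there is one, form one class, and the others are singletons. By construction:

$(*)$ An unmarked facet contains at most one ridge from each class. Two different classes meet at most one common unmarked facet.

**Step 2: rings.** Fix a ridge. Its chain defines a random bi-infinite path which uses each lifted cell $c$ with probability $w(c)/f$. Let $Z_\theta$ consist of the cell crossing angle $\theta$ and the next cell. This is a Markov process in $\theta$, with $2\pi$-periodic law.

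Every path has an unmarked facet in a mixing interval. Decomposing at the last such facet gives
$$\Pr(Z_{\theta'}=z\mid Z_\theta)\ge 2^{-C}C^{-1}\Pr(Z_{\theta'}=z)\qquad\text{if }\theta'-\theta\ge(C+20)h.$$
By iteration, the constant may be replaced by $3/4$ when $\theta'-\theta=\pi/4$ and $h_0(C)$ is small.

Divide one period into eight equal segments. For small $h_0$, a segment has fewer than two marks with probability less than $1/2$. Couple the first and fifth segments so that at least one of them always has two marks.

Each remaining gap consists of three segments, with end states $s,s'$ already chosen. Let $J$ be the joint law of the two intermediate states, with marginals $\pi_1,\pi_2$. Let $a_s$ be the law of the first given $s$, and $b_{s'}$ the law of the second given $s'$. Sample the intermediate states from
$$J+(a_s-\pi_1)\otimes\pi_2+\pi_1\otimes(b_{s'}-\pi_2).$$
This is a probability measure, since it has mass one and is at least $\frac14\pi_1\otimes\pi_2$. Its marginals are $a_s$ and $b_{s'}$, and its average over $(s,s')$ is $J$. Fill in each segment by its conditional law given its endpoints.

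Each of the eight segments now has its original law, and the path closes up. Multiplying by $f$, we obtain rational weights on rings with at least two marks. In these rings, every triple of consecutive cells has exactly its Markov frequency.

**Step 3: a complex of rings.** Take copies of the rings in these proportions. Regard each as a polygon whose vertices are cells and whose edges are facets.

Consider a marked facet between given cells $c,c'$. It occurs equally often in the rings at each of its ridges. Identify these polygon edges in groups, one for each ridge. Choose the groups so that the further neighbouring cells in the different rings are independently distributed. Call the resulting complex $\mathcal R$, and let $\Sigma_0\subset\mathcal R$ be the graph of unmarked edges.

A vertex of $\Sigma_0$ has a type $(c,\kappa)$, where $\kappa$ is a class of $c$. The number of vertices of this type is proportional to $w(c)$. Among them, the neighbouring cells are independent and have the transition laws.

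The complex $\mathcal R$ deformation retracts to the incidence graph of polygons and marked edges. Every polygon has at least two marks, so reduced loops in $\Sigma_0$ give nontrivial reduced loops in this graph. Thus the components of $\Sigma_0$ are $\pi_1$-injective. By M. Hall's theorem, $\mathcal R$ has finite regular covers inducing arbitrarily deep covers of them.

**Step 4: gluing the unmarked facets.** Split the weight of each cell $c$ by the following labelling. First choose a neighbour independently across each unmarked facet, using the transition law. Then label each class $\kappa$ by a uniformly chosen vertex of $\Sigma_0$ of type $(c,\kappa)$ having those neighbours.

An unmarked facet $Q$ now carries a pair $(c,c')$ and, for each of its ridges, an edge of $\Sigma_0$. The pair has weight $w(c)w(c')/m(Q)$. Given the pair, the edge labels are independent by $(*)$, and each is uniform among edges of its type by Step 3. This description is symmetric in $c$ and $c'$.

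We can therefore glue finitely many labelled cells along all unmarked facets, respecting labels. Let $P$ be the dual graph. Let $\Sigma$ be the graph with vertices (cell, class) and edges (unmarked facet, ridge). The labels define a covering $\Sigma\to\Sigma_0$ of constant degree.

By $(*)$, the map $\Sigma\to P$ is an immersion, and off-diagonal vertices of $\Sigma\times_P\Sigma$ have valence at most one. Hence $\Sigma$ gives malnormal families of finitely generated subgroups of free groups.

**Step 5: gluing the marked facets.** Apply Lemma 1 and Step 3, taking disjoint copies to equalize degrees. We obtain finite covers $P'$ of $P$ and $\mathcal R'$ of $\mathcal R$ whose induced covers of $\Sigma$ and $\Sigma_0$ are isomorphic over $\Sigma_0$. Glue the marked facets of the cells of $P'$ as prescribed by the marked edges of $\mathcal R'$. The cycle around any ridge follows the boundary of one polygon of $\mathcal R'$, so it is a ring. ∎

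## 3. Almost horizontal surfaces

Let $\mathcal V$ be the space of *horizontal planes* $\Pi\times\{x\}\subset\mathbb X$, where $\Pi\subset\mathbb H^3$ is a co-oriented geodesic plane. Let $\mu$ be its invariant measure. A *sheet* of an immersed surface in $Y$ is a connected lift to $\mathbb X$, together with a co-orientation of its projection to $\mathbb H^3$.

**Proposition 3.** *There are closed oriented surfaces $F_n$ immersed in $Y$, possibly disconnected, and numbers $N_n\to\infty$ such that:*

1. *on any compact set, the sheets are uniformly $o(1)$-close to horizontal planes in the smooth topology;*
2. *the counting measure on sheets, divided by $N_n$, converges weakly to $\mu$.*

*Proof.* We use parameters $1\gg\delta\gg\xi\gg\nu>0$. In this proof the constants $c,C>0$ are independent of them.

**Cells.** Put $\cosh R=\cot^2(\delta/2)$. A rhombus of side $R$ has angles $\alpha,\alpha'$ with
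$$\tan(\alpha/2)\tan(\alpha'/2)\cosh R=1.$$
Choose $\alpha$ uniformly in $[2\delta,3\delta]$, and erect the oriented normal lines at the four vertices.

The closing relation is holomorphic in the angles. We may therefore replace them by $\alpha+it$ and the corresponding complex $\alpha'$, with $|\operatorname{Im}\alpha'|\le|t|/2$. Consecutive lines remain coplanar and at distance $R$. The two feet of common perpendiculars on each line become separated by the imaginary part of its angle.

With probability $1/2$ take $t=0$. Otherwise let $t$ be the difference of two independent uniform points of $[-\xi,\xi]$. On each line choose a point uniformly among those within $\xi$ of both feet. This gives four unit vectors.

Distribute this configuration by Haar measure on the full group $\operatorname{Isom}(\mathbb H^3)$ and by volume on $X$. Replace each vertex independently by a uniform point of its $\nu$-ball in $T^1\mathbb H^3\times X$. Finally, round the vertices using a $\Gamma$-invariant partition with finitely many orbits and mesh much smaller than $\nu$.

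We obtain a weighted system of quadrilaterals. It is balanced, because reflection in the plane containing two consecutive lines fixes an unperturbed facet and exchanges its sides. Its steps lie in $[\delta/4,4\delta]$.

**Mixing.** Given one perturbed end, a facet has coordinates $(\theta,u,u',\zeta)$. Here $u,u'$ are the offsets of the near and far ends from the feet. The vector $\zeta\in\mathbb R^{2+d}$ records the complex distance between the lines minus $R$, and the displacement in $X$. Up to $o(\nu)$, it is the sum of orthogonal projections of the two perturbations. The angle $\theta$ is uniform, and the density of $(u,u',\zeta)$ is at most $C\xi^{-2}\nu^{-2-d}$.

Define the *core* by $|u|,|u'|\le\xi/5$ and $|\zeta|\le\nu/2$.

From any facet the chain reaches the core in two steps with probability at least $c$. Indeed, a cell with $t=0$ makes the far offset small. A cell with $t\ne0$ and angle $\alpha+it$ at our ridge then makes both offsets small. The fresh far perturbation puts $\zeta$ in the required ball with probability at least $c$, whatever the near perturbation is. The same holds for the reversed chain.

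Consider next two core facets at angular distance in $[2.1\delta,2.9\delta]$. The transition density between them is at least $c\delta^{-1}\xi^{-2}\nu^{-2-d}$. To see this, use a cell with $t\neq0$, angle $\alpha+it$ at our ridge, and near perturbation at most $\nu/4$.

The first estimate holds conditionally on all unrounded data, and both hold with room to spare. Thus both survive rounding. Combine two steps into the core, a bounded number of core steps, and two final steps controlled by the reversed chain. This shows that every ridge is $(C,4\delta)$-mixing.

**The surface.** Fix $\delta$ with $4\delta\le h_0(2C)$. Approximate the weights by rational balanced weights and apply Proposition 2. This gives a closed surface with holonomy in $\Gamma$.

Now let $\xi$, $\nu$, the mesh and the approximation error tend to zero. Valences are bounded, and every vertex is surrounded once. So each bounded combinatorial ball in the universal cover converges, after translation and passage to a subsequence, to part of a rhombus tiling of a horizontal plane.

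To smooth the surface, let $p_v$ be the base point of a vertex $v$, and let $d_v$ be signed distance from the plane normal to its vector. Near each cell take the zero set of
$$y\mapsto\sum_v\chi(\operatorname{dist}(y,p_v))\,d_v(y).$$
Here $\chi$ is a smooth cutoff at scale $10R$, and $v$ ranges over the combinatorially nearby vertices. Average the $X$-coordinates with the same weights. These local definitions agree on overlaps, are equivariant, and give (1).

The cell frequencies converge to those of an isometry-invariant measure on flat rhombi. Hence normalized area measure converges to the invariant measure on pointed horizontal planes. Integrating test functions along sheets gives (2). ∎

For large $n$, geodesics in a sheet project to curves of small curvature in $\mathbb H^3$. These are uniform quasigeodesics, so sheets project to uniformly properly embedded planes.

## 4. A model made of planes

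Two co-oriented planes *face each other at distance $\ell>0$* if the half-spaces behind them are at distance $\ell$.

Fix a small $\ell_*>0$. Any six distances $\ell_{ij}\in(0,\ell_*]$ determine four mutually facing planes, uniquely up to isometry, because their Gram matrix has signature $(3,1)$. These planes bound a truncated tetrahedron. It has a triangular face on each plane, and a right-angled hexagon orthogonal to each triple of planes. We regard the planes as its vertices, the common perpendiculars as its ridges, and the hexagons as its facets.

The cofactor formula for the dihedral angle is
$$\sin\theta_{12}=\sinh\ell_{12}\sqrt{\frac{|{\det}_{1234}|}{|{\det}_{123}\,{\det}_{124}|}}.$$
Thus $\theta_{12}/\ell_{12}$ is smooth on $[0,\ell_*]^6$ and close to $1$. When the four adjacent lengths vanish, $\theta_{12}=\vartheta(\ell_{12},\ell_{34})$, where
$$\sin\frac{\vartheta(\ell,\lambda)}2=\tanh\frac\ell2\,\cosh\frac\lambda2.\tag{1}$$
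This follows by making the first two boundary circles concentric.

We choose small parameters $\Delta,\varepsilon,\varepsilon',r$, in that order. An *edge* is a pair in $\mathcal V$ whose $X$-coordinates are within $r$ and whose planes face each other at a distance in $[\varepsilon,2\varepsilon]$ (a *long* edge) or in $[\varepsilon',2\varepsilon']$ (a *short* edge). A *triangle* or *tetrahedron* consists of three or four elements pairwise joined by edges, with no two long edges adjacent.

**Fans.** Fix a long edge $ab$ of length $\ell$. A tetrahedron on $ab$ with all other edges short has angle tending to $\vartheta(\ell,0)$ as $\varepsilon'\to0$.

We also use bipyramids made of $k+1$ tetrahedra around an interior axis. The equator contains $ab$, and all other boundary edges are short. In the limit $\varepsilon'=0$, the length $\lambda_k$ of the axis solves
$$\vartheta(\lambda_k,\ell)+k\,\vartheta(\lambda_k,0)=2\pi.$$
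For $k\ge k_0$ this has a simple root $\lambda_k\asymp1/k$ below $\ell_*$. The root persists for small $\varepsilon'$ as a smooth function of the boundary lengths. By (1), the limiting angle at $ab$ exceeds $\vartheta(\ell,0)$ by an amount $e_k\asymp\varepsilon/k^2$.

A *fan* is a chain of these tetrahedra and bipyramids glued consecutively around $ab$. We treat it as one cell. Its boundary lengths are local coordinates for its shape.

Every $\theta\in[\Delta,2\Delta]$ is within $\varepsilon^4$ of the limiting angle of a fan. To see this, start with $\lfloor\theta/\vartheta(\ell,0)\rfloor\asymp\Delta/\varepsilon$ tetrahedra. Repeatedly replace one by the bipyramid with the largest $e_k$ not exceeding the remaining deficit. Each replacement reduces the deficit by a fixed proportion, so $O(\log(1/\varepsilon))$ replacements suffice.

By compactness we need only finitely many types of fan. A partition of unity assigns to each $(\ell,\theta)$ a random type, with continuous probabilities. For small $\varepsilon'$, its actual angle is within $3\varepsilon^4$ of $\theta$.

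**The measure.** For each kind of cell, choose the boundary lengths independently and uniformly in their intervals. For a fan, choose its type using a uniform $\theta\in[\Delta,2\Delta]$. Position the cell by Haar measure on $\operatorname{Isom}(\mathbb H^3)$. Choose the $X$-coordinates independently of all this, as follows.

- For a tetrahedron, use $r^{-3d}\operatorname{vol}^4$ on quadruples with pairwise distances at most $r$.
- For a fan, use $r^{-d}\operatorname{vol}^2$ on pairs $(x_a,x_b)$ at distance at most $r$. Choose the other coordinates independently with probability density proportional to $(r/3-\operatorname{dist}(\cdot,o))_+$, where $o$ is the midpoint of $x_a,x_b$.

Suppose that $x_a,x_b,x_c$ are pairwise within $r$. By convexity of distance,
$$\text{the midpoint of }o\text{ and }x_c\text{ is within }3r/4\text{ of all three, and within }r/2\text{ of }o.\tag{2}$$
So the tetrahedra give every triangle a density comparable to $r^{-2d}$, relative to uniform lengths, Haar measure and volume.

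Multiply the fan measure by a small constant depending only on $X$. Multiply the measure on all-short tetrahedra by a large constant depending also on $\Delta,\varepsilon$. Tetrahedra then carry at least $2/3$ of the mass of each triangle. The model is balanced, by reflection in the plane of each hexagon.

**Lemma 4.** *In the sense of densities, long edges are $(C,3\Delta)$-mixing with $C$ depending only on $X$. Short edges are $(C',16\varepsilon')$-mixing with $C'$ independent of $\varepsilon'$ and $r$.*

*Proof.* The steps obey the stated bounds, since at most four tetrahedra of a fan meet a short edge.

By (2), two tetrahedra with short new edges bring the third $X$-coordinate within $r/4$ of $o$ with probability bounded below. From there, two tetrahedra reach any prescribed third coordinate and lengths, with density at least a constant times the uniform density. It remains to spread the angle while staying near $o$.

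At a long edge, use twenty fans and one tetrahedron whose opposite edge is long. By (1), varying that opposite length gives its step a density at least $c\varepsilon^{-3}$ on an interval of length $c\varepsilon^3$. The sum of the fan angles is within $60\varepsilon^4$ of a sum of twenty uniform variables on $[\Delta,2\Delta]$. Thus the total angle has density at least $c/\Delta$ on $[21\Delta,39\Delta]$. The mean step is at least $c\Delta$, so this is the required bound.

At a short edge, use tetrahedra whose opposite edge is long, of length $\lambda$. The step divided by the length of our edge is $C^1$-close to $\cosh(\lambda/2)$. So the step has density at least $c'/\varepsilon'$ on an interval of length $c'\varepsilon'$, where $c'$ is independent of $\varepsilon'$ and $r$. A correspondingly bounded number of steps spreads the angle over an interval of length $200\varepsilon'$. The mean step is comparable to $\varepsilon'$, which gives the bound. ∎

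Fix $\Delta$ with $3\Delta\le h_0(2C)$, then $\varepsilon$, and then $\varepsilon'$ with $16\varepsilon'\le h_0(2C')$. The parameter $r$ can still be arbitrarily small.

## 5. Acyclicity

Homology in §§5–6 has real coefficients. A complex is *$m$-acyclic* if its reduced homology vanishes in degrees at most $m$.

Call two elements of $\mathcal V$ *adjacent* if they form a short edge with all defining inequalities strict. Call $\sigma\subset\mathcal V$ *admissible* if its planes face one another at distances at most $\ell_*$ and its $X$-coordinates are pairwise within $r$. The empty set is allowed.

Let $\mathcal K(\sigma)$ be the abstract clique complex on the elements adjacent to all of $\sigma$. Let $U_k$ be the manifold of its ordered $k$-cliques, an open subset of $\mathcal V^k$. It is empty for large $k$.

**Lemma 5.** *The complex $\mathcal K(\sigma)$ is $(2-|\sigma|)$-acyclic.*

*Proof.* Put $q=2-|\sigma|$ and use descending induction on $|\sigma|$. There is nothing to prove for $|\sigma|\ge4$. For $|\sigma|=3$, the complex is nonempty by §4 and (2).

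Let $\mathcal S$ be the total complex of singular chains on all the $U_k$, $k\ge0$, taken alternating in the $k$ coordinates. A singular $i$-simplex of $U_k$ has degree $i+k-1$.

**The complex $\mathcal S$ has no homology in degrees at most $q$.** Filter by $k$. The first page consists of the alternating parts of $H_i(U_k)$. The $X$-coordinates contribute a contractible factor, by convexity.

- If $|\sigma|=2$, then $U_1\simeq S^1$ is connected.
- If $|\sigma|=1$, then $U_1$ is contractible. Also $U_2$ is connected, so $H_0(U_2)$ has no alternating part.
- If $\sigma=\emptyset$, then $U_1\simeq S^2$, $U_2\simeq T^1\mathbb H^3\simeq S^2$, and $U_3$ is connected. The two projections $U_2\to U_1$ have degrees $1$ and $-1$. So $H_2(U_2)$ is alternating and kills $H_2(U_1)$.

In each case $H_0(U_1)$ cancels the augmentation, and nothing else remains in degrees at most $q$.

**A comparison principle.** Let $Z$ be a manifold. Let $V_\tau\subset Z$ be open sets indexed by the simplices of a finite-dimensional complex, decreasing as $\tau$ grows, with $V_\emptyset=Z$. Suppose that each fibre $\{\tau:z\in V_\tau\}$ is $m$-acyclic. Form the total complex $B(Z)=\bigoplus_\tau C_*(V_\tau)$, graded by singular degree plus $\dim\tau$. Write $Z^\delta$ for $Z$ made discrete. Then
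$$B(Z)/B(Z^\delta)\text{ has no homology in degrees}\le m+1.\tag{3}$$

Indeed, Poincaré duality gives a spectral sequence
$$H_c^{\dim Z-i}(Z;\mathcal H_j\otimes\mathrm{or})\Rightarrow H_{i+j}B(Z),\qquad i\ge0,$$
where the stalks of $\mathcal H_j$ are the reduced homology groups of the fibres. So $B(Z)$ has no homology in degrees at most $m$, and
$$H_{m+1}B(Z)=H_c^{\dim Z}(Z;\mathcal H_{m+1}\otimes\mathrm{or}).$$
A cycle in one fibre is a cycle in all nearby fibres. Hence $\mathcal H_{m+1}$ is a quotient of a sum of constant sheaves on balls, extended by zero. Top compactly supported cohomology is right exact, so $H_{m+1}B(Z)$ is generated by cycles in single fibres. This proves (3).

**Comparison with $\mathcal K(\sigma)$.** Filter $\mathcal S$ by the number $j$ of nonconstant coordinates of a singular simplex. The part with $j=0$ computes the reduced homology of $\mathcal K(\sigma)$.

For $j\ge1$, let $V_\tau\subset U_j$ consist of the cliques adjacent to all of $\tau$. The $j$th graded piece is the alternating part of $B(U_j)/B'$, shifted up by $j$, where $B'$ is spanned by simplices with a constant coordinate. The fibres are the complexes $\mathcal K(\sigma\cup z)$, which are $(q-j)$-acyclic by induction.

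Now $B'$ is the sum of the complexes $B(Z)$ for the manifolds $Z$ obtained by making some coordinates of $U_j$ discrete. This family is closed under intersection. By (3) and Mayer–Vietoris, $B(U_j)/B'$ has no homology in degrees at most $q-j+1$.

Thus every graded piece with $j\ge1$ has no homology in degrees at most $q+1$. So $\mathcal K(\sigma)$ has the same reduced homology as $\mathcal S$ in degrees at most $q$. ∎

**Corollary 6.** *Let $L$ be a finite simplicial complex with a map from its vertices to $\mathcal V$ that takes each simplex injectively to an admissible set. Adjoin a new vertex for every element of $\mathcal V$, and all joins $\sigma*\tau$ with $\sigma\in L\cup\{\emptyset\}$ and $\tau\in\mathcal K(\sigma)$. The resulting complex is 2-acyclic.*

*Proof.* Filter the augmented chain complex by $|\sigma|$ and apply Lemma 5. ∎

## 6. Exactly balanced weights on sheets

Fix the model, including $r$. Write $F=F_n$ and $N=N_n$. In this section constants may depend on the model, and $o(1)$ refers to $n\to\infty$.

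An *edge* between two sheets is a common perpendicular in $\mathbb H^3$ leaving both on their positive sides. Its length must lie in one of the two allowed intervals, and the $X$-coordinates at its feet must be within $r$. For large $n$, two sheets have at most one edge in any given bounded region.

Triangles, tetrahedra and fans are tuples of sheets with edges of the prescribed kinds, within a fixed small tolerance of a model configuration. For large $n$, any three or four sheets pairwise joined by edges in a bounded region qualify, provided no two long edges are adjacent.

**Geometric realization.** For each triangle, choose equivariantly a smooth surface containing its three edges and $o(1)$-close to the plane of the model hexagon. Do the same inside each fan. With the sheets, these surfaces bound small perturbations of the model polyhedra. We obtain a system in the sense of §2.

Give a cell with $s$ sheets the weight $w=N^{-s}\rho$. Here $\rho$ is a continuous extension of the model density with respect to $\mu^s$, evaluated on nearby horizontal planes. Discard cells of weight zero. Every tetrahedron has weight comparable to $N^{-4}$.

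By Proposition 3, sums over sheets are Riemann sums for the model integrals. Convergence is uniform, since $Y$ is compact and the cutoffs on the remaining edges have null boundary in each fibre. In particular:

- The weights on the two sides of a triangle are comparable to $N^{-3}$ and differ by $o(N^{-3})$.
- The faces of cells lying on a sheet cover each of its points with total weight $(m_0+o(1))/N$. The constant $m_0>0$ is independent of the point, by homogeneity.

Form a CW complex $\mathcal C$ as follows. Start with the disjoint union of the sheets, triangulated by lifting a triangulation of $F$ of uniformly bounded geometry. Attach the common perpendiculars, hexagons and polyhedra. Make the attaching maps cellular by bounded equivariant homotopies in the sheets.

Let $s(\sigma)$ be the number of sheets of a cell $\sigma$ of $\mathcal C$. On invariant chains use the norm
$$\|z\|=\max_\sigma N^{s(\sigma)}|z(\sigma)|.$$
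A bounded region meets $O(N^{s-j})$ cells having $s$ sheets, $j$ of which are prescribed.

Fix a triangulation of $Y$. Cellular approximation gives a uniformly bounded chain map $\pi$ from invariant chains of $\mathcal C$ to $C_*(Y)$. Choose it to agree on the two co-orientations of each sheet. Let $[F]$ be the sum of all sheet triangles, oriented as the boundary of the positive side. Then $\pi[F]=0$.

The cycle
$$E=\partial w-(m_0/N)[F]$$
has norm $o(1)$ by the two estimates above. The homotopies of the attaching maps change a sheet coefficient only by $O(N^2)\cdot o(N^{-3})$.

**Lemma 7.** *There are uniformly bounded operators on invariant chains,*
$$T:C_i(Y)\to C_i(\mathcal C)\ \ (i\le3),\qquad D:C_i(\mathcal C)\to C_{i+1}(\mathcal C)\ \ (i\le2),$$
*with $\partial T=T\partial$ and $1-T\pi=\partial D+D\partial$. Moreover, $\pi Tb$ is homologous to $b$ for every 3-cycle $b$.*

*Proof.* Call a finite chain *bounded* if its number of cells, its coefficients and its diameter in $\mathbb X$ are bounded independently of $n$. We claim that every bounded reduced cycle of degree at most 2 bounds a random bounded chain. That chain uses the sheets of the cycle and boundedly many new sheets, each chosen uniformly from at least $cN$ possibilities.

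It suffices to prove this along a subsequence of any sequence of such cycles. We may therefore assume that their supports have constant combinatorial type and that, after translation, their sheets converge.

Collapse each sheet to a vertex. Corollary 6 fills a basis of the cycles of the limiting complex, using finitely many new planes. All inequalities on new edges are strict. So each new plane can be replaced by any sheet in a small neighbourhood, and there are at least $cN$ such sheets. Lift the filling to $\mathcal C$. The remaining error is a bounded cycle in the sheets, which we fill there because sheets are uniformly properly embedded planes. This proves the claim.

Now construct $T$ and $D$ cell by cell upstairs, in order of dimension. Send a vertex of $\mathbb X$ to a nearby vertex of a random sheet. At each later stage use the claim to fill $T\partial\sigma$, or $\sigma-T\pi\sigma-D\partial\sigma$. Use equivariant rules and take expectations.

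For the norm bound, fix an output cell $\tau$. There are $O(N^{s(\sigma)-j})$ nearby input cells $\sigma$ sharing exactly $j$ sheets with it. For each, $\tau$ occurs with probability $O(N^{j-s(\tau)})$. Hence its coefficient in $Dz$ is $O(\|z\|N^{-s(\tau)})$. The argument for $T$ is the same with $j=0$.

Finally, $\pi T$ comes from an equivariant, augmentation-preserving chain map of the free resolution $C_*(\mathbb X)$ in degrees at most 3. It therefore induces the identity on homology. ∎

**Proposition 8.** *For large $n$ there are positive rational weights $w'$ which satisfy the hypotheses of Proposition 2 and have $\partial w'\in\mathbb R[F]$. The classes of the cycles $\pi w'$ span $H_3(Y;\mathbb Q)$.*

*Proof.* The chain $\pi E=\partial\pi w$ is a boundary of size $o(1)$ in a fixed finite complex. So $\pi E=\partial b$ with $b=o(1)$. By Lemma 7, $E=\partial(Tb+DE)$. Put
$$w_1=w-Tb-DE.$$
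Then $\partial w_1=(m_0/N)[F]$, so $w_1$ is exactly balanced.

The correction involves only tetrahedra and changes their weights by $o(N^{-4})$. Thus $w_1=(1+o(1))w>0$, and tetrahedra carry more than half the weight of each facet. The bounded-length path integrals in Lemma 4 are also limits of Riemann sums. So the mixing conditions hold with constants $2C$ and $2C'$.

The space $\{z:\partial z\in\mathbb R[F]\}$ is rational, and all its rational points near $w_1$ have the required properties. By Lemma 7, $\pi$ maps this space onto $H_3(Y;\mathbb R)$. ∎

## 7. Proofs of the theorems

**Proof of Theorem C.** Apply Proposition 2 to the weights $w'$, and glue the geometric polyhedra along their hexagons. Around each edge the holonomy is trivial and the total angle is $2\pi$. We obtain a compact oriented hyperbolic manifold $W$ with holonomy in $\Gamma$. Its boundary covers the two co-oriented copies of $F$. The degree is constant because $\partial w'\in\mathbb R[F]$.

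Cell shapes and valences are bounded in terms of $\Delta,\varepsilon,\varepsilon'$. So $\partial W$ has a collar of width independent of $n$. On it the metric is $C^2$-close to $dt^2+\cosh^2t\,g_0$, where $g_0$ has curvature close to $-1$. Interpolating gives an auxiliary negatively curved metric on $W$ with totally geodesic boundary.

Consequently each component of $W$ has hyperbolic fundamental group, and its boundary subgroups form a malnormal quasiconvex family. Its double is a closed negatively curved 3-manifold. The group of the double is virtually compact special by geometrization and Agol's theorem [A]. This property passes to quasiconvex subgroups [H], so Lemma 1 applies to $W$.

For each component of $F$, choose one sufficiently deep regular cover and use it for both co-orientations. In the resulting finite cover of $W$, boundary components of the two co-orientations are isomorphic and occur equally often. Glue them in pairs.

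Locally, this joins the two sides of a sheet in $\mathbb H^3$. The result is therefore a closed hyperbolic manifold $M$ with holonomy in $\Gamma$. Each component is complete, so its holonomy is faithful and has image a cocompact lattice $\Lambda<\Gamma$. The sum of the fundamental classes of the components is a positive multiple of $[\pi w']$.

Assign equivariantly to each cell of the universal cover the $X$-coordinate of one of its corners. A path of length one meets boundedly many cells, and along it these coordinates change by at most $C''r$. Here $C''$ depends only on $\Delta,\varepsilon,\varepsilon'$. Hence $\ell_X\le C''r\,\ell$ on $\Lambda$. Choose $r\le\eta/C''$. The spanning assertion follows from Proposition 8. ∎

**Proof of Theorem A.** Take $\Lambda$ from Theorem C with $\eta<1$. Its traces are integers of $K$, so its invariant trace field $k$ is a non-real subfield of $K$.

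Suppose $k\ne K$. Then there is an embedding $\sigma:K\to\mathbb C$, different from the inclusion, which fixes $k$. Since $k$ is non-real, $\sigma$ is neither real nor the conjugate of the inclusion. It therefore corresponds to a factor $\mathbb H^3$ of $X$. But $\sigma$ fixes $\operatorname{tr}\gamma^2$ for every $\gamma\in\Lambda$. Thus $\ell_X(\gamma)\ge\ell(\gamma)$, a contradiction.

So $k=K$. The invariant quaternion algebra is a four-dimensional $K$-subalgebra of $A$, hence equals $A$.

Suppose $d>0$. The number $\sup_{\gamma\ne1}\ell_X(\gamma)/\ell(\gamma)$ is a commensurability invariant, since the ratio is determined by $\operatorname{tr}\gamma^2$ and is unchanged by taking powers. It is positive: at a complex place some trace is non-real, and at a split real place the nonsolvable group $\Lambda$ contains a hyperbolic element. Theorem C makes it arbitrarily small, so there are infinitely many commensurability classes. ∎

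**Proof of Theorem B.** By Borel's theorem, the volume regulators at the $r_2$ complex places identify $\mathcal B(K)\otimes\mathbb R$ with $\mathbb R^{r_2}$. The regulator of the Bloch invariant of a closed manifold is the vector of volumes of the Galois conjugates of its holonomy [NY, N].

For $\Lambda<\Gamma$, these volumes are the pairings of its fundamental class with the volume forms of the $\mathbb H^3$ factors of $\mathbb X$. Those forms are parallel and linearly independent on the closed manifold $Y$, so they are independent in cohomology. By Theorem C with $\eta<1$, the volume vectors of our manifolds span $\mathbb R^{r_2}$. Hence their Bloch invariants span $\mathcal B(K)\otimes\mathbb Q$. ∎
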